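\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\def\EE{\mathbb{E}}
\def\ve{\varepsilon}
\def\vs{\circledast}
\def\cs{\boxtimes}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\sech}{sech}
\begin{document}

\begin{center}
\LARGE\textbf{Collapse of Noisy Random Hypergraphs\\ and the Gap to Capacity}

\vspace{0.2in}
\small Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Give each vertex of a Poisson random hypergraph a sign, and observe the product of the signs on each hyperedge through a binary-input symmetric channel. This is an LT code, the inner part of a Raptor code. On an erasure channel, decoding by belief propagation amounts to hypergraph collapse, and the sizes of the hyperedges can be chosen so as to achieve capacity. We prove that no other channel has this property. The method is to interpolate between the rounds of the decoder and to follow the resulting fluid limit. At capacity the limit path must graze a boundary at every instant, and this forces the density of hyperedges of size six to be negative. The same method shows that irregular low-density parity-check codes stay a fixed distance from capacity on every non-erasure channel. Here the variable degrees are arbitrary, and the normalized check degrees need only have a bounded moment of some order greater than $3/2$. The check-regular, check-concentrated and Poisson families are all included.

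\emph{Keywords} hypergraph, fluid limit, belief propagation, Raptor code, LDPC code, capacity

\emph{AMS (2020) Mathematics Subject Classification}: Primary 94B35; Secondary 05C65, 05C80, 94A24
\end{abstract}

\section{Introduction}
\subsection{Motivation}
A sparse random system of parity constraints can often be solved by local steps, each of which passes information from some variables to their neighbours. When every constraint is either seen exactly or lost, the system can be tuned so that this procedure wastes almost nothing. We ask whether such tuning remains possible when the constraints are seen through noise.

The noiseless case shows what to look for. Take $N$ vertices and about $N\beta_j$ random hyperedges of each size $j\ge1$, and set $\beta(t)=\sum_j\beta_jt^j$. A hyperedge with a single remaining vertex, called a \emph{patch}, identifies that vertex, which is then deleted. Darling and Norris \cite{DN} analysed this \emph{collapse} by using the patches one at a time, in random order. They found that after $Nt$ deletions the number of patches is close to
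\begin{equation}\label{patch}
N(1-t)\big(\beta'(t)+\log(1-t)\big).
\end{equation}
By the time $Nz$ vertices have gone, the spent hyperedges, or \emph{debris}, outnumber them by about
\begin{equation}\label{debris}
N\int_0^z\big(\beta'(t)+\log(1-t)\big)\,dt .
\end{equation}
Thus the stock of patches must stay positive if the collapse is to continue, but any stock causes waste. An efficient collapse has to graze zero all the way. This dictates the choice $\beta'(t)\approx-\log(1-t)$, which is available because the coefficients of $-\log(1-t)$ are positive.

The result is the soliton distribution of Luby's LT codes \cite{L}, on which Shokrollahi's Raptor codes \cite{S06} are built. The connection with \cite{DN} is noted in \cite{MS}. These codes achieve the capacity of every erasure channel. For a general symmetric channel, Etesami and Shokrollahi \cite{ES} determined the proportions of hyperedges of sizes one and two that a capacity-achieving sequence would need. They deduced that no single sequence can serve for all channels. Their work leaves open whether a sequence designed for one given noisy channel can achieve its capacity.

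The same question is older for low-density parity-check (LDPC) codes. Irregular LDPC codes achieve capacity on erasure channels, with Poisson check degrees \cite{LMSS} or with all check degrees equal \cite{S99}. For other channels, numerical optimization by Richardson, Shokrollahi and Urbanke \cite{RSU} came very close. Chung, Forney, Richardson and Urbanke \cite{CFRU}, using concentrated check degrees, came within $0.0045$\,dB of the capacity of the Gaussian channel. These computations suggested the conjecture that the gap tends to zero as the degrees grow. The lower bounds on the gap known to us, such as those of \cite{SU}, vanish in that limit. Capacity can be achieved by spatial coupling \cite{KRU}, but this imposes a geometry on the hypergraph and does not decide the question for the original ensembles.

\subsection{Channels}
By a \emph{channel} we mean a symmetric probability measure $x$ on $[-1,1]$. On input $\sigma\in\{-1,1\}$ it gives an output with law $(1+\sigma a)x(da)$. Every binary-input memoryless symmetric channel takes this form when its output is replaced by the posterior mean of a uniform input. We call $x$ an \emph{erasure channel} if it is supported on $\{-1,0,1\}$. Set
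\[
m_k(x)=\int a^{2k}x(da),\qquad w_k=\frac1{2k(2k-1)},\qquad k\ge1,
\]
and note that $\sum_kw_k=\log2$. The \emph{information}, \emph{entropy} and \emph{error probability} of $x$ are
\begin{gather*}
I(x)=\int(1+a)\log(1+a)\,x(da)=\sum_kw_km_k(x),\\
H(x)=\log2-I(x),\qquad \ve(x)=\frac12\int(1-|a|)\,x(da).
\end{gather*}
Throughout, $W$ is a fixed channel, $c_k=m_k(W)$, and $C=I(W)$ is its capacity. We assume that $C>0$. If $W$ is not an erasure channel, then $0<c_k<c_1<1$ for all $k\ge2$.

\subsection{Combining Channels}
Write $a\oplus b=(a+b)/(1+ab)$. For finite symmetric measures $x$ and $y$, define $x\vs y$ and $x\cs y$ by
\begin{align*}
\int\phi\,d(x\vs y)&=\iint(1+ab)\,\phi(a\oplus b)\,x(da)y(db),\\
\int\phi\,d(x\cs y)&=\iint\phi(ab)\,x(da)y(db).
\end{align*}
The first integrand is taken to be $0$ when $ab=-1$. Both operations are commutative and associative. Their units, which serve as zeroth powers, are $\delta_0$ and $(\delta_{-1}+\delta_1)/2$ respectively.

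Let $D_1,D_2$ be independent outputs of channels $x,y$ on inputs $\sigma_1,\sigma_2$. Then $D_1D_2$ is an output of $x\cs y$ on input $\sigma_1\sigma_2$. If $\sigma_1=\sigma_2=\sigma$, then $D_1\oplus D_2$ is an output of $x\vs y$ on input $\sigma$. For a symmetric measure $\mu$ of finite mass $|\mu|$, a Poisson number of observations of one input is described by the channel
\[
\Exp(\mu)=e^{-|\mu|}\sum_{i\ge0}\mu^{\vs i}/i!\,.
\]

\subsection{Noisy Poisson Hypergraphs}
Let $\beta(t)=\sum_{j\ge1}\beta_jt^j$ have non-negative coefficients, with $0<\beta'(1)<\infty$. Take $N$ vertices, carrying independent uniform signs $\sigma_v$. Independently on each set of $j$ vertices, place a Poisson number of hyperedges, of mean $N\beta_j/\binom Nj$. For each hyperedge $e$ we observe an independent output $D_e$ of $W$ on input $\prod_{v\in e}\sigma_v$. There are about $N\beta(1)$ observations, so the \emph{rate} of this code is $(\log2)/\beta(1)$.

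\emph{Belief propagation} computes messages from hyperedges to their vertices by
\[
u^0_{ev}=0,\qquad
u^{n+1}_{ev}=D_e\prod_{v'\in e\setminus\{v\}}\ \bigoplus_{e'\ni v',\,e'\ne e}u^n_{e'v'} .
\]
The \emph{belief} at $v$ after $n$ rounds is $D^n_v=\bigoplus_{e\ni v}u^n_{ev}$, and $\sigma_v$ is estimated by its sign. A message equal to $\pm1$ is always correct, so these expressions are well defined. As is usual, we let $N\to\infty$ first and then $n\to\infty$. In the first limit $D^n_v$ becomes an output of the channel $x_n$, where
\begin{equation}\label{DE}
x_0=\delta_0,\qquad x_{n+1}=\Exp(Tx_n),\qquad Tx=\sum_jj\beta_j\,W\cs x^{\cs(j-1)} .
\end{equation}
See Proposition \ref{fluid}. The sequences $I(x_n)$ and $\ve(x_n)$ are monotone, and we write $I^*(\beta)$ and $\ve^*(\beta)$ for their limits. A sequence of series $\beta$ \emph{achieves capacity} if $\ve^*(\beta)\to0$ and the rate tends to $C$.

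\subsection{Purpose of This Paper}
We shall determine the channels for which a capacity-achieving sequence exists. We shall also disprove the conjecture for LDPC codes under a moment condition on the check degrees.

The plan is to prove an area inequality for a noisy collapse, which resembles (\ref{debris}), and then to show that the grazing it demands is impossible. The first step is a form of the \emph{matching condition}, which is known in coding theory for erasure channels \cite{AKB} and for general channels \cite{MMRU}. The new content lies in the obstructions to matching, given in Section \ref{sobs}.

\section{Results}
\subsection{Poisson Hypergraphs}
\begin{thm}\label{t1}
Suppose that $W$ is not an erasure channel. For every $\eta>0$ there is a $\delta=\delta(W,\eta)>0$ such that every $\beta$ with $I^*(\beta)>\eta$ satisfies
\[
I^*(\beta)\le C\beta(1)-\delta .
\]
Consequently, a channel of positive capacity admits a capacity-achieving sequence if and only if it is an erasure channel.
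\end{thm}

In a Raptor code the beliefs are handed to an outer code. Suppose that this code has rate greater than $\eta$ and treats the beliefs as outputs of a memoryless channel. Its rate is then at most $I^*(\beta)$, so the overall rate is at most $C\log2/(\log2+\delta)$.

\begin{example}\label{erasure}
Let $W$ be an erasure channel, so that $C=c_1\log2$. Each $x_n$ is an erasure channel, and $t_n=m_1(x_n)$ satisfies $t_{n+1}=1-\exp(-c_1\beta'(t_n))$. Given $\eta\in(0,1)$, take
\[
c_1\beta'(t)=\eta+\sum_{j=1}^Jt^j/j .
\]
For large $J$ we have $c_1\beta'(t)+\log(1-t)>0$ on $[0,1-\eta]$, so $\ve^*(\beta)\le\eta/2$. Also $c_1\beta(1)=\eta+J/(J+1)$. This gives the known half of the dichotomy \cite{L,S06}.
\end{example}

\begin{example}
Let $W$ be any other channel, and set
\begin{equation}\label{pq}
p=\frac{c_2}{c_1-c_2},\qquad q=\frac{c_3}{c_1-c_3}.
\end{equation}
For instance, a channel which flips its input with probability $f\in(0,1/2)$ has $c_k=(1-2f)^{2k}$. We shall see that any limit of a capacity-achieving sequence would satisfy
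\begin{equation}\label{forced}
\begin{split}
c_1\beta'(t)={}&t+t^2+\big(\tfrac13-3p\big)t^3+(1+20p+45p^2)t^4\\
&-\big(\tfrac95+131p+765p^2+819p^3+45q(1+3p)^2\big)t^5+O(t^6).
\end{split}
\end{equation}
The constant and linear terms are those of \cite{ES}. The formal case $p=q=0$ is the limit of vanishing signal-to-noise ratio, studied in \cite{SJ}. The coefficient of $t^5$ should equal $6c_1\beta_6$, but it is negative for every $W$.
\end{example}

\subsection{Parity-Check Codes}\label{sldpc}
In an LDPC code the hyperedges, now called checks, are exact constraints, and it is the vertices which are observed through $W$. Let $L_i$ be the proportion of vertices of degree $i$, and $R_j$ the proportion of checks of size $j$. Both distributions have finite support in $\{2,3,\dots\}$. Set
\[
d=\sum_jjR_j,\qquad r=\frac1d\sum_iiL_i,\qquad \lambda_i=\frac{iL_i}{rd},\qquad\rho_j=\frac{jR_j}d,
\]
and $\rho(t)=\sum_j\rho_jt^{j-1}$. There are $r$ checks per vertex, and the \emph{design rate} is $(1-r)\log2$. For channels $x$ and $y$ write
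\[
\lambda(y)=\sum_i\lambda_iy^{\vs(i-1)},\qquad\rho(x)=\sum_j\rho_jx^{\cs(j-1)} .
\]
As $N\to\infty$, the messages of belief propagation into and out of the checks are described \cite{RU01} by
\begin{equation}\label{DE2}
y_0=\delta_0,\qquad x_n=W\vs\lambda(y_n),\qquad y_{n+1}=\rho(x_n).
\end{equation}
Say that $(L,R)$ \emph{decodes} $W$ if $\ve(x_n)\to0$.

\begin{thm}\label{t2}
Suppose that $W$ is not an erasure channel. Let $\gamma\in(1/2,1]$ and $K\ge1$. There is a $\delta=\delta(W,\gamma,K)>0$ such that, whenever $(L,R)$ decodes $W$ and
\begin{equation}\label{moment}
\sum_jR_j(j/d)^{1+\gamma}\le K,
\end{equation}
the design rate is at most $C-\delta$. The same holds, for arbitrary $R$, if (\ref{moment}) is replaced by $L_2\ge1/K$.
\end{thm}

Condition (\ref{moment}) places no restriction on $L$ or on $d$. It holds with $\gamma=1$ and $K=2$ whenever the standard deviation of the check size is at most its mean. In particular, optimization over concentrated check degrees, as in \cite{CFRU}, cannot close the gap. We do not settle the case of completely arbitrary $(L,R)$. Theorem \ref{t2} shows that a capacity-achieving sequence would need both $L_2\to0$ and divergence of the sum in (\ref{moment}) for every $\gamma>1/2$.

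The two theorems are proved in Section \ref{sproof}.

\section{Randomized Propagation}
\subsection{Rule for Releasing Messages}
One round of belief propagation may change the beliefs by a large amount. We obtain a continuous limit path by interpolating between rounds. This can be realized by making the changes one at a time, in random order, which resembles the collapse in \cite{DN}. During the time interval $[n,n+1]$, let each pair $(e,v)$ replace $u^n_{ev}$ by $u^{n+1}_{ev}$ at an independent uniform time. Write $D^s_v$ for the $\oplus$-sum of the messages held at $v$ at time $s$.

Set $\mu_0=\beta'(1)\delta_0$ and $\mu_{n+1}=Tx_n$. For $s\in[n,n+1]$ set
\[
\mu_s=(n+1-s)\mu_n+(s-n)\mu_{n+1},\qquad x_s=\Exp(\mu_s).
\]
This agrees with (\ref{DE}) at integer times. Every $\mu_s$ has mass $\beta'(1)$. Linear interpolation between rounds is also the device used in \cite{MMRU}.

\subsection{Fluid Limit}
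The next result follows from the usual argument for density evolution \cite{RU01}.

\begin{prop}\label{fluid}
For all $s\ge0$ and all bounded measurable $\phi$, as $N\to\infty$,
\[
\frac1N\sum_v\phi(\sigma_vD_v^s)\to\int\phi(a)(1+a)\,x_s(da)\quad\text{in probability.}
\]
\end{prop}

\begin{proof}
The belief $D_v^s$ depends only on the neighbourhood of $v$ of depth $\lceil s\rceil$. For $j\le N$, the number of hyperedges of size $j$ at a vertex is Poisson of mean $j\beta_j$, and their other vertices are chosen uniformly. Consider the random hypertree in which every vertex bears such Poisson numbers of new hyperedges. Since $\beta'(1)<\infty$, it is almost surely finite to any given depth. So the neighbourhoods of two given vertices can be coupled with two independent hypertrees, so as to agree with probability tending to $1$.

On the hypertree, given the sign $\sigma$ of the root, the messages held there at time $s$ form a Poisson process of intensity $(1+\sigma a)\mu_s(da)$. This follows by induction on $\lceil s\rceil$ from the interpretations of $\vs$ and $\cs$. Hence the belief at the root is an output of $x_s$ on input $\sigma$. The average in the statement therefore has the required limiting mean, and its variance tends to $0$.
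\end{proof}

For parity-check codes we use the same rule. Thus $y_s$ is the linear interpolation of the sequence $y_n$ in (\ref{DE2}), and $x_s=W\vs\lambda(y_s)$.

\section{Entropy and Order for Channels}
This section collects standard facts. For more detail see \cite[Chapter 4]{RU08}, and see \cite{KYMP} for the systematic use of moments.

\subsection{Entropy}
Under $\vs$ and the total variation norm, the finite symmetric signed measures form a commutative Banach algebra. In this algebra $\Exp(\mu)$ is the exponential of $\mu-|\mu|\delta_0$. Extend $H$ to a bounded linear functional by $H(x)=\sum_kw_k\int(1-a^{2k})x(da)$.

Observe independent uniform signs $\sigma_1,\sigma_2$ through channels $x,y$. The chain rule for the pair $(\sigma_1\sigma_2,\sigma_1)$ gives $H(x)+H(y)=H(x\cs y)+H(x\vs y)$. Since $m_k(x\cs y)=m_k(x)m_k(y)$, we obtain
\begin{equation}\label{dual}
H(x\vs y)=\sum_kw_k\int(1-a^{2k})\,x(da)\int(1-b^{2k})\,y(db).
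\end{equation}
By bilinearity this holds for signed measures too.

\subsection{Convex Order}
For symmetric measures of equal mass, write $x\preceq y$ if $\int\phi\,dx\le\int\phi\,dy$ for all continuous convex $\phi$. Every channel satisfies $\delta_0\preceq x$. If $\phi$ is convex, then so are the functions $a\mapsto\phi(ab)$ and $a\mapsto(1+ab)\phi(a\oplus b)$, the latter being a perspective of $\phi$. Hence $\cs$, $\vs$, $\Exp$, $T$, $\lambda$ and $\rho$ all preserve the order.

Suppose that $x\preceq y$. Both $a^{2k}$ and $k(2k-1)a^2-a^{2k}$ are convex on $[-1,1]$, so
\begin{equation}\label{compare}
0\le m_k(y)-m_k(x)\le k(2k-1)\big(m_1(y)-m_1(x)\big).
\end{equation}
If $x$ and $y$ are channels then, by Strassen's theorem \cite{St}, there are random variables $D\sim x$ and $D'\sim y$ with $\EE(D'\mid D)=D$. In particular
\begin{equation}\label{strassen}
\EE(D'-D)^2=m_1(y)-m_1(x).
\end{equation}

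\subsection{Fourier Transform and Stability}
For $a=\tanh(\xi/2)$ set $v(a)=\sqrt{1-a^2}=\sech(\xi/2)$. Define
\[
F_x(\omega)=\int_{(-1,1)}v(a)\cos(\omega\xi)\,x(da),\qquad B(x)=F_x(0).
\]
By symmetry the integrand may be replaced by $(1+a)^{1/2+i\omega}(1-a)^{1/2-i\omega}$. Since $1\pm(a\oplus b)=(1\pm a)(1\pm b)/(1+ab)$, it follows that $F_{x\vs y}=F_xF_y$.

We shall use the \emph{stability condition} of \cite{RSU}, in the form given in \cite[Chapter 4]{RU08}: if $(L,R)$ decodes $W$, then
\begin{equation}\label{stab}
\kappa:=\lambda_2\,\rho'(1)\,B(W)\le1 .
\end{equation}

\section{Patches and Debris}
\subsection{Poisson Hypergraphs}
We have $\mu_0\preceq\mu_1$. By induction, $\mu_s$ and $x_s$ increase with $s$ in the convex order. Moreover, for $s\in[n,n+1]$,
\[
\mu_s\preceq\mu_{n+1}=Tx_n\preceq Tx_s .
\]
Write $m_k(s)=m_k(x_s)$ and $M_k(s)=m_k(\mu_s)$. These functions are continuous, piecewise smooth and non-decreasing, and they vanish at $0$. Define
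\[
P_k(s)=m_k(Tx_s)-m_k(\mu_s)=c_k\beta'(m_k(s))-M_k(s).
\]
This measures the information which the hyperedges could deliver but have not yet delivered. By (\ref{compare}),
\begin{equation}\label{Pk}
0\le P_k(s)\le k(2k-1)P_1(s).
\end{equation}
On an erasure channel all the $m_k(s)$ have a common value $t$, and $P_k=c_1\beta'(t)+\log(1-t)$. So $P_k$ takes over the role of the patches in (\ref{patch}), and the next result corresponds to (\ref{debris}).

\begin{prop}\label{area1}
For every $\beta$,
\[
\frac12\int_0^\infty P_1(s)\,dm_1(s)\le C\beta(1)-I^*(\beta).
\]
\end{prop}

\begin{proof}
At non-integer times $\dot x_s=x_s\vs\dot\mu_s$, and $\dot\mu_s$ has total mass $0$. So (\ref{dual}) gives
\[
\frac d{ds}I(x_s)=\sum_kw_k(1-m_k)\dot M_k .
\]
Integrate the $k$th term by parts, and write $m=m_k(n)$. We get
\begin{align*}
\int_0^n(1-m_k)\,dM_k+\int_0^nP_k\,dm_k
&=(1-m)M_k(n)+c_k\beta(m)\\
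&\le c_k\big((1-m)\beta'(m)+\beta(m)\big)\le c_k\beta(1),
\end{align*}
by (\ref{Pk}) and the convexity of $\beta$. Multiply by $w_k$ and sum to obtain
\[
I(x_n)+\sum_kw_k\int_0^nP_k\,dm_k\le C\beta(1).
\]
Now discard the terms with $k\ge2$ and let $n\to\infty$.
\end{proof}

\subsection{Parity-Check Codes}
In the setting of Section \ref{sldpc}, the same induction shows that $x_s$ and $y_s$ increase and that $y_s\preceq\rho(x_s)$. Here we write $m_k(s)=m_k(x_s)$, $M_k(s)=m_k(y_s)$ and
\[
P_k(s)=\rho(m_k(s))-M_k(s)\ge0 .
\]

\begin{prop}\label{area2}
If $(L,R)$ decodes $W$, then
\[
\frac{rd}2\int_0^\infty P_1(s)\,dm_1(s)\le C-(1-r)\log2 .
\]
In particular $r\ge r_0$, where $r_0=H(W)/\log2$.
\end{prop}

\begin{proof}
Set $z_s=W\vs\sum_iL_iy_s^{\vs i}$. Then $z_0=W$ and $\dot z_s=rd\;x_s\vs\dot y_s$, so
\[
-\frac d{ds}H(z_s)=rd\sum_kw_k(1-m_k)\dot M_k .
\]
As before, with $m=m_k(n)$,
\[
\int_0^n(1-m_k)\,dM_k+\int_0^nP_k\,dm_k\le(1-m)\rho(m)+\int_0^m\rho(t)\,dt\le\int_0^1\rho(t)\,dt=\frac1d .
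\]
Hence
\[
H(W)-H(z_n)+\frac{rd}2\int_0^nP_1\,dm_1\le r\log2 .
\]
Since $\ve(x_n)\to0$, we have $m_k(y_n)\to1$ for all $k$. Also $y_n\preceq z_n$, so $H(z_n)\to0$. The result follows because $H(W)=\log2-C$.
\end{proof}

\section{Obstructions to Grazing}\label{sobs}
We now study states at which the stock of patches is zero, or nearly so. For Poisson hypergraphs we look near the start of the path, and for parity-check codes near its end.

\subsection{Moments of a Poisson Sum}
In this subsection $\mu$ is any finite symmetric measure, and
\[
M_k=m_k(\mu),\qquad m_k=m_k(\Exp(\mu)),\qquad \ell_k=\max_{j\le k}M_j^{1/j}.
\]
All implied constants are absolute. In particular they do not depend on $|\mu|$.

\begin{lemma}\label{expand}
We have
\begin{gather}
(1-m_1)^2M_1\le m_1\le M_1,\label{e0}\\
m_k-M_k=O(\ell_{k-1}^{\,k}),\qquad 2\le k\le5 .\label{e1}
\end{gather}
Moreover, if $\ell=\ell_5<1$, then
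\begin{align}
m_1={}&M_1-M_1^2+\big(\tfrac53M_1^3+M_1M_2\big)-\big(\tfrac{13}3M_1^4+7M_1^2M_2+M_2^2\big)\notag\\
&+\big(\tfrac{227}{15}M_1^5+\tfrac{134}3M_1^3M_2+20M_1M_2^2+3M_1^2M_3+M_2M_3\big)+O(\ell^6),\label{m1}\\
m_2={}&M_2+3M_1^2-\big(14M_1^3+12M_1M_2\big)\notag\\
&+\big(67M_1^4+120M_1^2M_2+18M_2^2+6M_1M_3\big)+O(\ell^5),\label{m2}\\
m_3={}&M_3+15M_1M_2+15M_1^3+O(\ell^4).\label{m3}
\end{align}
\end{lemma}

\begin{proof}
For $u\in[0,1]$ set $x^u=\Exp(u\mu)$ and $f_k(u)=m_k(x^u)$. The derivative of $x^u$ is $x^u\vs\mu-|\mu|x^u$. Hence $f_k(0)=0$ and
\[
f_k'(u)=\iint\big(G_k(a^2,b^2)-a^{2k}\big)\,x^u(da)\mu(db),
\]
where
\[
G_k(a^2,b^2)=\frac12\left(\frac{(a+b)^{2k}}{(1+ab)^{2k-1}}+\frac{(a-b)^{2k}}{(1-ab)^{2k-1}}\right).
\]
Now $G_1(X,Y)-X=Y(1-X)^2/(1-XY)$, which lies between $Y(1-X)^2$ and $Y$. So $f_1$ is non-decreasing and, by Jensen's inequality, $(1-f_1)^2M_1\le f_1'\le M_1$. This proves (\ref{e0}).

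The function $G_k(X,Y)$ is rational, with denominator $(1-XY)^{2k-1}$. It takes values in $[0,1]$ on the unit square, and equals $X^k+Y^k$ when $XY=0$. Therefore
\[
G_k=X^k+Y^k+XY\,Q_k(X,Y),
\]
where $Q_k$ is bounded on the square and analytic at the origin. So Taylor estimates for $Q_k$ at the origin are valid on the whole square. Put $Z=X+Y$. Since $G_k$ vanishes to order $k$, we have $Q_k=O(Z^{k-2})$ for $k\ge2$. Thus
\[
f_k'=M_k+O\Big(\sum_{i=1}^{k-1}f_iM_{k-i}\Big).
\]
Induction on $k$ gives (\ref{e1}), together with $f_k(u)=O(\ell_k^{\,k})$.

The binomial series gives
\begin{align*}
Q_1&=-2+Z-2XY+XYZ+O(Z^4),\\
Q_2&=6-12Z+6(X^2+6XY+Y^2)+O(Z^3),\\
Q_3&=15Z+O(Z^2).
\end{align*}
Hence, with $S=f_2M_1+f_1M_2$,
\begin{align*}
f_1'&=M_1-2f_1M_1+S-2f_2M_2+f_3M_2+f_2M_3+O(\ell^6),\\
f_2'&=M_2+6f_1M_1-12S+6(f_3M_1+6f_2M_2+f_1M_3)+O(\ell^5),\\
f_3'&=M_3+15S+O(\ell^4).
\end{align*}
Give $M_j$ the weight $j$, so that a monomial of weight $w$ is $O(\ell^w)$. Every $f_i$ on the right is multiplied by some $M_j$. So the terms of each weight are found by integrating terms of lower weight, and a monomial with $i$ factors carries the power $u^i$. Up to weight three we find
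\begin{align*}
f_1&=uM_1-u^2M_1^2+\tfrac53u^3M_1^3+u^2M_1M_2+O(\ell^4),\\
f_2&=uM_2+3u^2M_1^2-14u^3M_1^3-12u^2M_1M_2+O(\ell^4),\\
f_3&=uM_3+15u^2M_1M_2+15u^3M_1^3+O(\ell^4).
\end{align*}
On substituting these, the terms of weight four in $f_1(1)$ and $f_2(1)$ are, respectively,
\begin{gather*}
-\big(\tfrac56+\tfrac72\big)M_1^4-\big(\tfrac23+\tfrac{13}3+2\big)M_1^2M_2-M_2^2,\\
\big(\tfrac52+42+\tfrac{45}2\big)M_1^4+(2+52+66)M_1^2M_2+18M_2^2+6M_1M_3 .
\end{gather*}
One more substitution gives the terms of weight five in $f_1(1)$:
\begin{multline*}
\big(\tfrac{26}{15}+\tfrac{67}5\big)M_1^5+\big(\tfrac72+\tfrac{365}{12}+7+\tfrac{15}4\big)M_1^3M_2\\
+\big(\tfrac23+\tfrac{19}3+8+5\big)M_1M_2^2+(2+1)M_1^2M_3+M_2M_3 .
\end{multline*}
This proves (\ref{m1})--(\ref{m3}).
\end{proof}

\subsection{The Start of the Path}
Let $\mathcal K\subseteq\mathbb R^{10}$ be the closure of the set of vectors $(m_k,M_k)_{k\le5}$ arising from finite symmetric measures $\mu$. The estimates of Lemma \ref{expand} remain true on $\mathcal K$, as do the inequalities $0\le m_k\le m_1$. Call a point of $\mathcal K$ with $m_1<1$ a \emph{grazing point} for $\beta$ if
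\[
M_k=c_k\beta'(m_k),\qquad 1\le k\le5 .
\]

\begin{prop}\label{start}
Suppose that $W$ is not an erasure channel. Let $\beta$ be any power series with non-negative coefficients and $\beta(1)<\infty$. Then there is a $t_0>0$ such that $\beta$ has no grazing point with $0<m_1<t_0$.
\end{prop}

\begin{proof}
Suppose, to the contrary, that there is a sequence of grazing points along which $t=m_1$ is positive and tends to $0$. All estimates below are taken along this sequence, with constants depending on $W$ and $\beta$. Set
\[
h(z)=c_1\beta'(z)=\sum_{j\ge0}h_jz^j,\qquad\theta_k=c_k/c_1,
\]
so that $M_k=\theta_kh(m_k)$. By (\ref{e0}) we have $h(t)=t+O(t^2)$. Hence $h_0=0$, $h_1=1$ and $\ell_1=O(t)$.

Let $2\le k\le5$ and assume that $\ell_{k-1}=O(t)$. Then $M_k=\theta_km_k(1+O(t))$, while $m_k-M_k=O(t^k)$ by (\ref{e1}). Since $\theta_k<1$, both $m_k$ and $M_k$ are $O(t^k)$. By induction $\ell_5=O(t)$. This is the step which fails for an erasure channel.

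Write $a=M_1=h(t)$. By (\ref{m1}), $t=a-a^2+O(a^3)$, so $h_2=1$. With $p$ and $q$ as in (\ref{pq}), the grazing equations for $k=2,3$ now give
\[
M_2=p\,(m_2-M_2+m_2^2)+O(a^6),\qquad M_3=q\,(m_3-M_3)+O(a^6).
\]
Substitute (\ref{m2}) and (\ref{m3}), and solve one order at a time. We obtain
\[
M_2=b_2a^2+b_3a^3+b_4a^4+O(a^5),\qquad M_3=ga^3+O(a^4),
\]
where
\begin{align*}
b_2&=3p,\\
b_3&=-p(14+12b_2)=-14p-36p^2,\\
g&=15q(1+b_2)=15q(1+3p),\\
b_4&=p\big(-12b_3+67+120b_2+18b_2^2+6g+(3+b_2)^2\big)\\
&=76p+546p^2+603p^3+6pg .
\end{align*}
Then (\ref{m1}) becomes $t=a-a^2+A_3a^3+A_4a^4+A_5a^5+O(a^6)$, with
\begin{align*}
A_3&=\tfrac53+b_2=\tfrac53+3p,\\
A_4&=-\tfrac{13}3+b_3-7b_2-b_2^2=-\tfrac{13}3-35p-45p^2,\\
A_5&=\tfrac{227}{15}+b_4-7b_3-2b_2b_3+\tfrac{134}3b_2+20b_2^2+(3+b_2)g\\
&=\tfrac{227}{15}+308p+1062p^2+819p^3+45q(1+3p)^2 .
\end{align*}
Reversion of this series gives
\begin{multline*}
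a=t+t^2+(2-A_3)t^3+(5-5A_3-A_4)t^4\\
+(14-21A_3-6A_4+3A_3^2-A_5)t^5+O(t^6),
\end{multline*}
and the right side is that of (\ref{forced}). But $a=h(t)$, and an expansion valid along a sequence $t\to0$ determines the Taylor coefficients of $h$. Hence $6c_1\beta_6=h_5\le-9/5$, which is impossible.
\end{proof}

\subsection{The End of the Path}
Return to parity-check codes. Near the end of decoding, uncertainty survives mainly along chains of vertices of degree two. Weighted by $v$, the variable $\xi$ performs a symmetric random walk along such a chain. For an erasure channel this walk stays at $0$. For any other channel it spreads, and we show that this rules out a stationary state. The effect resembles the slowing of a travelling front by a cut-off \cite{BD}.

\begin{prop}\label{end}
Suppose that $W$ is not an erasure channel, and let $\gamma\in(1/2,1]$ and $K\ge1$. There is a $b_0=b_0(W,\gamma,K)\in(0,1/2]$ with the following property. Let $(L,R)$ satisfy (\ref{moment}), (\ref{stab}) and $r\ge r_0$. Let $y$ be a channel, and set $y^+=\rho(W\vs\lambda(y))$. If $y\preceq y^+$ and $0<B(y)\le b_0$, then
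\[
m_1(y^+)-m_1(y)\ge B(y)^7 .
\]
\end{prop}

\begin{proof}
Write $b=B(y)\le1/2$ and $P=m_1(y^+)-m_1(y)$. Fix $\omega\in(0,1]$. Define $\psi$ on $[0,1]$ by $\psi(0)=0$ and
\[
\psi(v)=v\cos(\omega\xi),\qquad v=\sech(\xi/2),\quad\xi\ge0 .
\]
Then $|\psi(v)|\le v$ and
\[
|\psi'(v)|=\left|\cos(\omega\xi)+\frac{2\omega\sin(\omega\xi)}{\tanh(\xi/2)}\right|\le6,
\]
because $|\sin(\omega\xi)|\le\xi\wedge1$ and $\tanh(\xi/2)\ge\frac25(\xi\wedge1)$. Also $|v(a)-v(a')|\le(2|a-a'|)^{1/2}$. So (\ref{strassen}) and Jensen's inequality give
\begin{equation}\label{close}
|B(y^+)-b|\le\zeta,\qquad|F_{y^+}(\omega)-F_y(\omega)|\le6\zeta,\qquad\text{where }\zeta=\sqrt2\,P^{1/4}.
\end{equation}

A sample from $y^+$ may be generated as follows. Choose $J$ with law $(\rho_j)$. Choose $J-1$ independent types with law $(\lambda_i)$. For each one, of type $i$ say, draw an independent factor from $W\vs y^{\vs(i-1)}$. Then multiply the factors.

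Let $V$ be the value of $v$ at the product, and let $v_1,v_2,\dots$ be its values at the factors of type $2$. Write $\Sigma$ for the sum of the $v_l$ and $U$ for their maximum, both being $0$ if there are none. Set $\Delta=\Sigma-U$. Let $V'$ be the minimum of $1$ and the sum of the values of $v$ at all the other factors. We have
\[
v(a)\vee v(a')\le v(aa')\le\big(v(a)^2+v(a')^2\big)^{1/2}
\]
and $(\sum_lv_l^2)^{1/2}\le(U\Sigma)^{1/2}\le U+\Delta/2$. Therefore
\begin{equation}\label{sandwich}
U\le V\le U+\tfrac12\Delta+V'=\Sigma-\tfrac12\Delta+V' .
\end{equation}

Set $\chi(\omega)=F_W(\omega)/B(W)$. Since $F$ is multiplicative,
\[
\EE\Sigma=\kappa b\le b,\qquad\EE\sum_l\psi(v_l)=\kappa\chi(\omega)F_y(\omega).
\]
As $b\le1/2$, we have $\sum_{i\ge3}\lambda_ib^{i-1}\le3b^2/(rd)$. By (\ref{moment}), $\EE J^\gamma\le Kd^\gamma$. Using $1\wedge z\le z^\gamma$, we deduce that
\begin{equation}\label{higher}
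\EE V'\le\EE\Big(1\wedge\frac{3b^2J}{rd}\Big)\le K(3/r_0)^\gamma\,b^{2\gamma}.
\end{equation}

Take expectations in (\ref{sandwich}). Since $\EE V=B(y^+)\ge b-\zeta$, we find that
\[
\EE\Delta\le2\zeta+2\,\EE V' .
\]
It also follows from (\ref{sandwich}) that
\[
\Big|\psi(V)-\sum_l\psi(v_l)\Big|\le6(V-U)+\Delta\le4\Delta+6V' .
\]
Hence $|F_{y^+}(\omega)-\kappa\chi(\omega)F_y(\omega)|\le8\zeta+14\,\EE V'$. Combined with (\ref{close}), this gives
\begin{equation}\label{key}
\big(1-\kappa\chi(\omega)\big)F_y(\omega)\le14(\zeta+\EE V').
\end{equation}

It remains to bound the left side from below. The function $\chi$ is the characteristic function of $\xi$ under the probability measure $v(a)W(da)/B(W)$. This law is symmetric. It is not concentrated at $0$, because $W$ is not an erasure channel. So there is an $\alpha=\alpha(W)>0$ such that $0\le\chi(\omega)\le1-\alpha\omega^2$ for all small $\omega$. Next, $\cos(\omega\xi)\ge1/2$ when $\xi\le1/\omega$, and $v\le2e^{-1/(2\omega)}$ otherwise. Thus
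\[
F_y(\omega)\ge b/2-3e^{-1/(2\omega)} .
\]
Choose $\omega=b^{(2\gamma-1)/4}$. When $b$ is small enough, the left side of (\ref{key}) is at least $\alpha b^{\gamma+1/2}/4$. If $P<b^7$, then (\ref{higher}) and (\ref{key}) imply that
\[
\tfrac14\alpha\,b^{\gamma+1/2}\le14\sqrt2\,b^{7/4}+14K(3/r_0)^\gamma\,b^{2\gamma}.
\]
Both exponents on the right exceed $\gamma+1/2$. So the inequality fails for all $b\le b_0$, where $b_0$ depends only on $W$, $\gamma$ and $K$.
\end{proof}

\begin{rem}
The bound (\ref{higher}) explains the restriction $\gamma>1/2$. With heavier tails, a few very large checks can make the vertices of degree three as important as those of degree two.
\end{rem}

\section{The Gap to Capacity}\label{sproof}
\subsection{Proof of Theorem \ref{t1}}
\begin{proof}
Suppose that the first assertion fails for some $\eta$. Then there are series $\beta^{(\nu)}$, $\nu\in\mathbb N$, with $I^*(\beta^{(\nu)})>\eta$ and
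\[
\delta_\nu:=C\beta^{(\nu)}(1)-I^*(\beta^{(\nu)})\to0 .
\]
Here $\delta_\nu\ge0$ by Proposition \ref{area1}. Since $I^*\le\log2$, the numbers $\beta^{(\nu)}(1)$ are bounded. Pass to a subsequence along which every coefficient converges. The limit series $\beta$ has non-negative coefficients and $\beta(1)<\infty$, and the derivatives of $\beta^{(\nu)}$ converge to $\beta'$ uniformly on $[0,1/2]$. Take $t_0$ from Proposition \ref{start}, and fix $\tau>0$ with $2\tau<\min\{t_0,\eta,1/2\}$.

Every channel satisfies $I(x)\le m_1(x)$. So, for each $\nu$, the function $m_1(s)$ rises continuously from $0$ to a value above $2\tau$. By Proposition \ref{area1} there is a time $s_\nu$ at which
\[
\tau\le m_1(s_\nu)\le2\tau,\qquad P_1(s_\nu)\le2\delta_\nu/\tau .
\]
By (\ref{Pk}), $P_k(s_\nu)\to0$ for every $k$. The vectors $(m_k(s_\nu),M_k(s_\nu))_{k\le5}$ lie in $\mathcal K$ and are bounded. Any limit point of them is a grazing point for $\beta$ with $0<m_1<t_0$. This contradicts Proposition \ref{start}, and proves the first assertion.

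By Jensen's inequality, $H(x)\le-\ve\log\ve-(1-\ve)\log(1-\ve)$, where $\ve=\ve(x)$. So, along a capacity-achieving sequence, both $I^*(\beta)$ and $C\beta(1)$ tend to $\log2$. By the first assertion, $W$ must then be an erasure channel. The converse was shown in Example \ref{erasure}.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
\begin{proof}
Let $(L,R)$ decode $W$ and satisfy (\ref{moment}). Then (\ref{stab}) holds, and $r\ge r_0>0$ by Proposition \ref{area2}. Take $b_0$ from Proposition \ref{end}, and set
\[
\tau=\min\{b_0^2/4,\ (1-c_1)/2\}.
\]
Consider $u(s)=1-\rho(m_1(s))$. This function is continuous and decreases to $0$. Since $x_0=W$ and all checks have size at least two, $u(0)\ge1-c_1\ge2\tau$. Choose $s_1<s_2$ with $u(s_1)=2\tau$ and $u(s_2)=\tau$.

We claim that $P_1(s)\ge\tau^7$ on $[s_1,s_2]$. This is clear if $P_1(s)\ge2\tau$. Otherwise
\[
\int v(a)^2\,y_s(da)=u(s)+P_1(s)\in[\tau,4\tau].
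\]
Since $v^2\le v$, and by the Cauchy--Schwarz inequality, we then have $\tau\le B(y_s)\le2\sqrt\tau\le b_0$. Proposition \ref{end}, applied to $y_s$, proves the claim.

Put $\Gamma=m_1(s_2)-m_1(s_1)$. By (\ref{moment}),
\[
\tau=\rho(m_1(s_2))-\rho(m_1(s_1))\le\sum_j\rho_j\,(1\wedge j\Gamma)\le K(d\,\Gamma)^\gamma .
\]
So Proposition \ref{area2} gives
\[
C-(1-r)\log2\ \ge\ \frac{rd}2\,\tau^7\,\Gamma\ \ge\ \frac{r_0}2\,\tau^7\Big(\frac\tau K\Big)^{1/\gamma}.
\]
The right side is positive and depends only on $W$, $\gamma$ and $K$.

Suppose finally that $L_2\ge1/K$, in place of (\ref{moment}). We may assume that $r\le1$, since otherwise the design rate is negative. By (\ref{stab}),
\[
\sum_jR_j(j/d)^2=\frac{\rho'(1)+1}d\le\frac r{2L_2B(W)}+\frac12\le\frac K{2B(W)}+\frac12 .
\]
Thus (\ref{moment}) holds with $\gamma=1$ and a constant depending only on $W$ and $K$, and the first part applies.
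\end{proof}

\end{document}
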